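# Maximal $L^q$-regularity for the parabolic $p$-Laplace equation and for convex gradient flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of $u_t-\Delta_pu=f$ with zero initial and boundary data satisfy
$$\|u_t+\Delta_pu\|_{L^q}\le (q^*-1)\|f\|_{L^q},\qquad q^*=\max\Big\{q,\frac q{q-1}\Big\},$$
for all $1<p,q<\infty$, in every dimension and on every open set. The constant is sharp. We also prove a weak type $(1,1)$ bound and all mixed $L^r_tL^q_x$ bounds. The estimates hold for every completely accretive subdifferential. In addition, every convex gradient flow in a Hilbert space has maximal $L^r$-regularity for $1<r<\infty$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and nonempty, $Q=(0,T)\times\Omega$ and $1<p<\infty$. Consider
$$u_t-\Delta_pu=f\ \text{ in }Q,\qquad u=0\ \text{ on the parabolic boundary},\tag{1}$$
where $\Delta_pu=\operatorname{div}(|Du|^{p-2}Du)$. The maximal regularity problem asks whether $f\in L^q$ forces each of $u_t$ and $\Delta_pu$ to lie in $L^q$.

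### Previous results

- For linear equations, de Simon [dS] proved maximal $L^r$-regularity for analytic semigroups on Hilbert spaces. Lamberton [Lm] proved maximal regularity in $L^q$ for symmetric semigroups that contract every $L^q$.
- For nonlinear equations, Brezis [Br] proved maximal $L^2$-regularity for all convex gradient flows; see also [AH]. Cianchi and Maz'ya [CM] proved the corresponding $L^2$ estimate for $D(|Du|^{p-2}Du)$.
- For $q\ne2$, the parabolic Calderón–Zygmund theory of Acerbi–Mingione [AM] and Andrade–Bögelein–Duzaar–Moring [ABDM] estimates $Du$, but not $u_t$. Lee, Lian, Yun and Zhang [LLYZ] proved that $u_t$ is locally bounded when $f=0$ and $p>2$.
- For the elliptic equation, De Filippis, Kuusi and Mingione [DKM] recently proved that $\Delta_pu\in L^q$ implies $|Du|^{p-2}Du\in W^{1,q}_{\rm loc}$ for $1<q<2+\sigma_0(n,p)$.

To my knowledge, maximal $L^q$-regularity for (1) with general $p$ was not known for any $q\neq2$.

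### New results

**Theorem A.** Let $f\in L^2(Q)$, let $u$ solve (1), and let $1<q,r<\infty$.

1. We have $\|u_t+\Delta_pu\|_{L^q(Q)}\le(q^*-1)\|f\|_{L^q(Q)}$, and the constant is optimal for every $n,p,\Omega,T$. In particular, $u_t$ and $\Delta_pu$ each have norm at most $\frac{q^*}2\|f\|_{L^q(Q)}$.
2. For all $\lambda>0$, $\ \lambda\,|\{|u_t|>\lambda\}|\le\|f\|_{L^1(Q)}$.
3. $\|u_t\|_{L^r(0,T;L^q)}+\|\Delta_pu\|_{L^r(0,T;L^q)}\le C(q,r)\|f\|_{L^r(0,T;L^q)}$.

These estimates are special cases of two abstract theorems. Let $H$ be a real Hilbert space, let $E:H\to(-\infty,\infty]$ be proper, convex and lower semicontinuous, and put $A=\partial E$. We consider
$$u'+\xi=f,\qquad \xi(t)\in Au(t)\ \text{ a.e.},\qquad u(0)=u_0.\tag{2}$$

Let $(\Omega,m)$ be a $\sigma$-finite measure space and $H=L^2(\Omega,m)$. The operator $A$ is *completely accretive* [BC] if
$$\langle\eta_1-\eta_2,\gamma(y_1-y_2)\rangle\ge0\qquad(\eta_i\in Ay_i)\tag{CA}$$
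for every nondecreasing Lipschitz $\gamma:\mathbb R\to\mathbb R$ with $\gamma(0)=0$.

**Theorem B.** Assume (CA). Let $u$ solve (2) with $f\in L^2(0,T;H)$, and let $\eta\in Au_0$. Then, on $Q=(0,T)\times\Omega$, for $1<q<\infty$ and $\lambda>0$,
$$\|u'-(\xi-\eta)\|_{L^q(Q)}\le(q^*-1)\|f-\eta\|_{L^q(Q)},\qquad \lambda|\{|u'|>\lambda\}|\le\|f-\eta\|_{L^1(Q)}.$$

**Theorem C.** Assume one of the following.

- **(H)** $E$ is any proper convex lower semicontinuous functional, $X=H$ and $q=2$.
- **(L)** Condition (CA) holds, $1<q<\infty$ and $X=L^q(\Omega,m)$.

Let $u$ solve (2) with $f\in L^2(0,T;H)$, and let $\eta\in Au_0$. For $1<r<\infty$ and every Muckenhoupt weight $\omega\in A_r(\mathbb R)$,
$$\int_0^T\|u'\|_X^r\,\omega\,dt\le C(q,r,[\omega]_{A_r})\int_0^T\|f-\eta\|_X^r\,\omega\,dt.$$
Moreover, $\lambda|\{t:\|u'(t)\|_X>\lambda\}|\le C(q)\int_0^T\|f-\eta\|_X\,dt$ for all $\lambda>0$.

Case (H) extends Brezis' theorem to every exponent $r$. Case (L) is the nonlinear version of Lamberton's theorem. The assumption $f\in L^2$ is only qualitative. By density and (4) below, the strong estimates extend to mild solutions with $f-\eta\in L^r(0,T;X)$, where $\xi:=f-u'$.

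**Examples.** Adding two subgradient inequalities shows that (CA) holds whenever
$$E\big(y_1-\gamma(y_1-y_2)\big)+E\big(y_2+\gamma(y_1-y_2)\big)\le E(y_1)+E(y_2)$$
for all $\gamma$ with $\gamma(0)=0$ and $0\le\gamma'\le1$. For $E(y)=\int\Phi(x,Dy)\,dx$ with $\Phi(x,\cdot)$ convex, this inequality holds pointwise, because the two gradients on the left are complementary convex combinations of $Dy_1$ and $Dy_2$.

Problem (1) corresponds to $\Phi=|Dy|^p/p$ on the closure of $C_c^\infty(\Omega)$ in the norm $\|y\|_2+\|Dy\|_p$. The same argument covers Neumann conditions, fixed obstacles, orthotropic and double phase energies, and the fractional $p$-Laplacian. By relaxation it covers the total variation flow. Case (H) also applies to systems.

### Method

To handle merely integrable sources in degenerate elliptic equations, Kim and Lee [KL] replace pointwise arguments by two steps. They slide test graphs and estimate the contact set in measure, and they absorb the source by a corrector before comparing with the homogeneous equation. Our argument has two similar steps in the time variable.

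On each line $x=\text{const}$ we slide segments of slope $\pm\lambda$ along the graph of $u$. This produces a function $w$ with $w_t=u_t$ on the contact set and $|w_t|=\lambda$ elsewhere. The main observation is that $w$ satisfies an energy inequality with no error term. Sliding forward in time treats $q<2$, and sliding backward treats $q>2$. A corrector and a comparison with the homogeneous flow then give Theorem C.

The function $w$ is a nonlinear version of Landes' time regularization [Ln], and is related to Riesz's rising sun lemma. Spatial obstacle problems play an analogous role in [OSS, DKM]. To obtain the sharp constant we use Burkholder's function [Bu2] and Osękowski's integration method [Os].

## 2. Preliminaries

We use the following facts from [Br, Chapters II–III].

**(P1)** Let $y\in\overline{D(E)}$ and $f\in L^2(a,b;H)$. There is a unique *solution with source $f$* starting from $y$. This means that $u\in C([a,b];H)$ is locally absolutely continuous in $(a,b)$, $u(a)=y$, and $\xi:=f-u'\in Au$ a.e. If $E(y)<\infty$, then $u'\in L^2(a,b;H)$.

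**(P2)** Call $(u,\xi)$ a *path* if $u\in W^{1,2}(a,b;H)$, $\xi\in L^2(a,b;H)$ and $\xi\in Au$ a.e. Along a path, $E(u)$ is absolutely continuous with derivative $\langle\xi,u'\rangle$. The time reversal of a path is again a path.

**(P3)** Let $S_t$ be the flow with zero source, and $A^0y$ the element of $Ay$ of least norm. For $y\in\overline{D(E)}$, $y_0\in D(A)$ and $t>0$,
$$S_ty\in D(A),\qquad \|A^0S_ty\|_H\le\|A^0y_0\|_H+\|y-y_0\|_H/t.$$
Also $\|S_hy_0-y_0\|_H\le h\|A^0y_0\|_H$, and $(S_hy_0-y_0)/h\to-A^0y_0$ as $h\downarrow0$.

**(P4)** Put $R_\nu=(I+\nu A)^{-1}$. The Moreau envelopes $E_\nu$ are $C^1$ and increase to $E$ as $\nu\downarrow0$. They satisfy $\nabla E_\nu(y)=(y-R_\nu y)/\nu\in AR_\nu y$.

We allow $X$-norms to be infinite. By Fatou's lemma they are lower semicontinuous on $H$. In both cases (H) and (L), the standard contraction estimates hold [Br, BC]:
$$\|R_hy_1-R_hy_2\|_X\le\|y_1-y_2\|_X,\tag{3}$$
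$$\|u_1(t)-u_2(t)\|_X\le\|u_1(s)-u_2(s)\|_X+\int_s^t\|f_1-f_2\|_X\qquad(s\le t).\tag{4}$$
Here $u_i$ is a solution with source $f_i$.

Let $j(y)=y$ in case (H) and $j(y)=|y|^{q-2}y$ in case (L). The map $j:X\to X^*$ is uniformly continuous on bounded sets, with a modulus depending only on $q$ and the bound. We have
$$\langle\eta_1-\eta_2,j(y_1-y_2)\rangle\ge0\quad\text{if }\eta_i\in Ay_i\text{ and }y_1-y_2,\ \eta_1-\eta_2\in X.\tag{5}$$
In case (L) this follows from (CA) with $\gamma(s)=\operatorname{sign}(s)\min\{|s|^{q-1},k|s|\}$ and $k\to\infty$.

Finally, if $\eta\in Au(a)$, then (P2) and convexity give
$$\int_a^b\langle\xi-\eta,u'\rangle\,dt=E(u(b))-E(u(a))-\langle\eta,u(b)-u(a)\rangle\ge0.\tag{6}$$

## 3. Sliding in time

In this section (CA) holds. We write $\operatorname{Sign}$ for the sign graph, with $\operatorname{Sign}0=[-1,1]$.

**Lemma 1.** Let $(u,\xi)$ be a path on $[a,b]$ and let $\lambda>0$. There is $w\in W^{1,2}(a,b;H)$ such that $w(a)=u(a)$, $w'\in\lambda\operatorname{Sign}(u-w)$ a.e., and
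$$E(w(b))\le E(u(a))+\int_a^b\langle\xi,w'\rangle\,dt.\tag{7}$$

*Proof.* Apply (P1) to the functional $\lambda\|\cdot\|_{L^1}$ on $H$. This gives $z\in W^{1,2}(a,b;H)$ with $z(a)=0$ and $z'+\lambda\operatorname{Sign}z\ni u'$. Put $w=u-z$. It remains to prove (7).

Let $\gamma(s)=\max\{-\lambda,\min\{\lambda,s/\varepsilon\}\}$. Solve the Lipschitz differential equations in $H$
$$w_\varepsilon'=\gamma(u-w_\varepsilon),\qquad y_\nu'=\gamma(u+\nu\xi-y_\nu),\qquad w_\varepsilon(a)=y_\nu(a)=u(a).$$
Put $\zeta=\nabla E_\nu(y_\nu)\in AR_\nu y_\nu$. Then $u+\nu\xi-y_\nu=(u-R_\nu y_\nu)+\nu(\xi-\zeta)$. By the monotonicity of $\gamma$, and then (CA),
$$\langle\xi-\zeta,y_\nu'\rangle\ge\langle\xi-\zeta,\gamma(u-R_\nu y_\nu)\rangle\ge0.$$
Since $\frac d{dt}E_\nu(y_\nu)=\langle\zeta,y'_\nu\rangle$, we obtain for $\nu\le\mu$
$$E_\mu(y_\nu(b))\le E_\nu(y_\nu(b))\le E(u(a))+\int_a^b\langle\xi,y_\nu'\rangle\,dt.$$
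By Gronwall's lemma, $y_\nu\to w_\varepsilon$ in $W^{1,2}(a,b;H)$ as $\nu\to0$. Letting $\nu\to0$ and then $\mu\to0$ proves (7) for $w_\varepsilon$.

Next, $w_\varepsilon'\in\lambda\operatorname{Sign}(u-w_\varepsilon-\varepsilon w_\varepsilon')$. The monotonicity of $\operatorname{Sign}$ gives $\langle w_\varepsilon'-w',\,w-w_\varepsilon-\varepsilon w'_\varepsilon\rangle\ge0$. Hence
$$\frac d{dt}\|w_\varepsilon-w\|_H^2\le-2\varepsilon\langle w'_\varepsilon-w',w_\varepsilon'\rangle\le\varepsilon\big(\|w'\|_H^2-\|w'_\varepsilon\|_H^2\big).$$
Integrating shows that $w_\varepsilon\to w$ uniformly and that $w_\varepsilon'$ is bounded in $L^2(a,b;H)$. Thus $w_\varepsilon'\rightharpoonup w'$, and (7) follows by lower semicontinuity. ∎

For a function $v$ on $I\times\Omega$, where $I=[a,b]$, let $\bar v(x)$ be its mean over $I$. Let $v^*$ be its uncentered Hardy–Littlewood maximal function in $t$, with $v$ extended by zero.

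**Lemma 2.** Let $(u,\xi)$ be a path on $I$, let $\eta\in Au(a)$, and put $v=u'$. For each $\lambda>0$ there are two decompositions $v=\psi+\phi$ in $L^2(I\times\Omega)$, called *forward* and *backward*, with the following properties.

1. $|\psi|\le\lambda$, and $\phi=0$ a.e. on $\{|\psi|<\lambda\}\cup\{v^*\le\lambda\}$.
2. $\overline{\psi\phi}=\lambda|\bar\phi|$ for a.e. $x$.
3. $\iint(\xi-\eta)\theta\ge0$, where $\theta:=\psi$ for the forward decomposition and $\theta:=\phi$ for the backward one.

*Proof.* *Forward.* Take $w$ from Lemma 1 and put $z=u-w$, $\psi=w'$, $\phi=z'$. For a.e. $x$, the function $z(\cdot,x)$ is absolutely continuous and vanishes at $a$. Almost everywhere on the contact set $\{z=0\}$ we have $\phi=0$. Off this set, $\psi=\lambda\operatorname{sign}z$. Thus $\psi\phi=\lambda\partial_t|z|$, and integration over $I$ proves property 2.

If $z(t,x)\ne0$ and $s<t$ is the preceding zero of $z(\cdot,x)$, then
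$$0<|z(t,x)|\le\int_s^t(|v|-\lambda).$$
So $v^*(t,x)>\lambda$, which completes the proof of property 1. Property 3 follows from (7) and
$$E(w(b))-E(u(a))\ge\langle\eta,w(b)-u(a)\rangle=\iint\eta\psi.$$

*Backward.* Apply Lemma 1 to the reversed path and reverse time again. We obtain $w$ with $w(b)=u(b)$, $w'\in\lambda\operatorname{Sign}(w-u)$ and
$$E(w(a))\le E(u(b))-\iint\xi w'.$$
Put $\psi=w'$ and $\phi=v-\psi$. Time reversal changes the signs of $v,\psi,\phi$ simultaneously, so properties 1 and 2 persist. By (P2) and convexity,
$$\iint\xi\phi\ge E(w(a))-E(u(a))\ge\langle\eta,w(a)-u(a)\rangle=\iint\eta\phi.\qquad∎$$

## 4. The sharp estimate

### Proof of Theorem B

Replacing $E$ by $E-\langle\eta,\cdot\rangle$ and $f$ by $f-\eta$, we may assume $\eta=0$. Put $v=u'$, so that $f=v+\xi$. By Lemma 2, both decompositions satisfy
$$\iint\theta^2\le\iint v\theta\le\iint f\theta.\tag{8}$$
On $\{|v|>\lambda\}$ we have $|\psi|=\lambda$. The forward case of (8) therefore gives $\lambda^2|\{|v|>\lambda\}|\le\lambda\|f\|_1$, which is the weak type bound.

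Now assume $f\in L^q$, and put
$$g=v-\xi=2v-f,\qquad s=|f|+|g|,\qquad\mu=2\lambda.$$
Burkholder's pointwise inequality [Bu2] states that
$$|g|^q-(q^*-1)^q|f|^q\le q(1-1/q^*)^{q-1}\,s^{q-1}\big(|g|-(q^*-1)|f|\big).$$
It therefore suffices to prove
$$\iint s^{q-1}\big(|g|-(q^*-1)|f|\big)\le0.\tag{9}$$
For $q=2$ the integrand is $-4\xi v$, so (9) is (6).

**The case $1<q<2$.** Use the forward decomposition and set
$$U_\mu=\begin{cases}g^2-f^2,&s\le\mu,\\ (\mu-|f|)^2-f^2,&s>\mu.\end{cases}$$
We claim that $U_\mu\le(2\psi-f)^2-f^2=4(\psi^2-f\psi)$. There are two possibilities.

- If $|2\psi|=\mu$, then $|2\psi-f|\ge|\mu-|f||$. The latter is at least $|g|$ when $s\le\mu$.
- If $\psi=v$, then $2\psi-f=g$ and $|g|\ge|f|-\mu$. When $s>\mu$ we also have $|g|>\mu-|f|$.

This proves the claim, so $\iint U_\mu\le0$ by (8).

The negative part of $U_\mu$ is at most $\min\{f^2,2\mu|f|\}$, which is integrable against $\mu^{q-3}\,d\mu\,dm\,dt$. Fubini's theorem thus applies, and (9) follows from
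$$\int_0^\infty U_\mu\,\mu^{q-3}d\mu=\frac{s^q}q-\frac{2|f|s^{q-1}}{q-1}+\frac{(|g|-|f|)s^{q-1}}{2-q}=\frac{2s^{q-1}}{q(2-q)}\Big(|g|-\frac{|f|}{q-1}\Big).$$

**The case $q>2$.** Use the backward decomposition and set
$$V_\mu=\big((|g|-\mu)^2-f^2\big)\mathbf 1_{\{s>\mu\}}=(s-\mu)_+^2-2|f|(s-\mu)_+.$$
We claim that $V_\mu\le(g-2\psi)^2-f^2=4(\phi^2-f\phi)$.

- If $|2\psi|=\mu$, the right side is at least $(|g|-\mu)^2-f^2$. This is nonnegative when $s\le\mu$.
- If $\phi=0$, the right side is zero and $|g|\le\mu+|f|$. When $s>\mu$ we get $||g|-\mu|\le|f|$, so $V_\mu\le0$.

Hence (8) gives
$$\iint(s-\mu)_+^2\le2\iint|f|(s-\mu)_+.\tag{10}$$

We first check that $s\in L^q$. By (10) and Cauchy–Schwarz, $\iint(s-\mu)^2_+\le4\iint_{\{s>\mu\}}f^2$. Integrating against $\mu^{q-3}d\mu$ over $(0,L)$ yields
$$\iint\min\{s,L\}^q\le C(q)\iint f^2\min\{s,L\}^{q-2}.$$
The left side is finite because $s\in L^2$. Hölder's inequality and $L\to\infty$ give $s\in L^q$.

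Now integrate (10) against $\mu^{q-3}d\mu$ over $(0,\infty)$:
$$\frac2{q(q-1)(q-2)}\iint s^q\le\frac2{(q-1)(q-2)}\iint|f|s^{q-1}.$$
Since $s-q|f|=|g|-(q-1)|f|$, this is (9). ∎

### Optimality in Theorem A

Suppose that part 1 of Theorem A holds with a constant $\beta$. We may assume $B_R(0)\subset\Omega$, and we now write $s=|x|$.

Choose nonnegative $\kappa\in C_c^\infty(0,T)$ and $\zeta\in C^\infty_c(0,R)$, equal to $1$ on open intervals $I$ and $J$ respectively. The function
$$u_*=\kappa(t)\int_{s}^\infty\zeta^{1/(p-1)}$$
has compact support, and both $\partial_tu_*$ and $\Delta_pu_*$ are bounded. For a real trigonometric polynomial $P$ on $\mathbb T^2$ and $0\ne\chi\in C_c^\infty(I\times J)$, put
$$u=u_*+\rho^{3/2}\chi(t,s)\,P\Big(\frac t{\rho^2},\frac s{\rho\sqrt{p-1}}\Big).$$
On the support of $\chi$ we have $u_s=-1+O(\rho^{1/2})$. Hence, uniformly as $\rho\to0$,
$$\rho^{1/2}u_t=\chi\,\partial_1P+o(1),\qquad\rho^{1/2}\Delta_pu=\chi\,\partial_2^2P+o(1).$$
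In the limit we obtain
$$\|\partial_1P+\partial_2^2P\|_{L^q(\mathbb T^2)}\le\beta\|\partial_1P-\partial_2^2P\|_{L^q(\mathbb T^2)}.$$
So the multiplier $(i\tau-k^2)/(i\tau+k^2)$ has norm at most $\beta$ on real trigonometric polynomials of mean zero.

We conclude by Bourgain's transference argument [Bo]. For $1\le l\le L$, let $\epsilon_l=\pm1$, and let $d_l(\vartheta_1,\dots,\vartheta_l)$ be a real trigonometric polynomial with mean zero in $\vartheta_l$. Replace $\vartheta_l$ by $\vartheta_l+N^{2l}t$ if $\epsilon_l=1$, and by $\vartheta_l+N^ls$ if $\epsilon_l=-1$. On the $(t,s)$-frequencies of $d_l$, the multiplier tends to $\epsilon_l$ as $N\to\infty$.

Apply the multiplier bound, integrate its $q$-th power in $\vartheta$, and let $N\to\infty$. This gives
$$\Big\|\sum\epsilon_ld_l\Big\|_q\le\beta\Big\|\sum d_l\Big\|_q.$$
By density, this inequality holds for all dyadic martingale differences. Its best constant is $q^*-1$ by [Bu1], so $\beta\ge q^*-1$. ∎

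## 5. Proof of Theorem C

Assume (H) or (L), and write $\|\cdot\|=\|\cdot\|_X$. By (6) or Theorem B, a solution on $I=[a,b]$ with $\eta\in Au(a)$ satisfies
$$\|u'\|_{L^q(I;X)}\le\tfrac{q^*}2\|f-\eta\|_{L^q(I;X)}.\tag{11}$$
We first refine (11) in the situation where $-\eta$ is close to the mean velocity and $f$ is small.

**Lemma 3.** Let $u$ be a solution on $I=[a,b]$, with $\eta\in Au(a)$ and $f-\eta\in L^q(I;X)$. Then $v=u'$ satisfies
$$\int_I\big(\|v\|-2\|\bar v\|\big)_+^q\,dt\le C(q)\,\|f-\eta-\bar v\|_{L^q(I;X)}\,\|v\|_{L^q(I;X)}^{q-1}.$$

*Proof.* Put $e=f-\eta-\bar v=(v-\bar v)+(\xi-\eta)$. If $q=2$, the claim follows from (6), because
$$\int\|v-\bar v\|^2=\int\langle v-\bar v,v\rangle\le\int\langle e,v\rangle.$$

Otherwise use Lemma 2, forward if $q<2$ and backward if $q>2$. Property 3 gives
$$\iint(v-\bar v)\theta\le\iint e\,\theta.\tag{12}$$
For a.e. $x$, property 2 and $|\bar\psi|\le\lambda$ give
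$$\overline{(v-\bar v)\theta}=\overline{(\theta-\bar\theta)^2}+\lambda|\bar\phi|-\bar\psi\bar\phi\ge0.$$
Property 2 also gives the identities
$$\overline{(v-\bar v)\psi}=\overline{(\psi-\bar v)^2}+\lambda|\bar\phi|-\bar v\bar\phi,\qquad
\overline{(v-\bar v)\phi}=\overline{\phi^2}+\lambda|\bar\phi|-\bar v\bar\phi.$$
When $\lambda\ge|\bar v|$, the term $\lambda|\bar\phi|-\bar v\bar\phi$ is nonnegative. Where $|v|>\lambda$, we have $|\psi-\bar v|\ge\lambda-|\bar v|$ and $|\phi|\ge|v|-\lambda$. So for every $\lambda>0$, the left side of (12) is at least
$$\iint\big(\min\{|v|-\lambda,\ \lambda-|\bar v|\}\big)_+^2.$$

For the right side, property 1 gives $|\psi|\le\min\{\lambda,v^*\}$ and $|\phi|\le2v^*\mathbf 1_{\{v^*>\lambda\}}$. Insert these bounds in (12) and integrate against $\lambda^{q-3}d\lambda$. On the left keep only the points with $|v|>2|\bar v|$ and $\frac58|v|\le\lambda\le\frac78|v|$. The result is
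$$\iint(|v|-2|\bar v|)_+^q\le C(q)\iint|e|\,(v^*)^{q-1}.$$
The triangle inequality in $X$, Hölder's inequality and the maximal theorem finish the proof. ∎

A *step source* is a step function of time with values in $H\cap X$. The next lemma corrects a solution on a small set of times so that its source becomes bounded. It is a nonlinear counterpart of the semigroup Calderón–Zygmund decomposition of Duong and McIntosh [DM].

**Lemma 4 (corrector).** Let $u$ be a solution on $[0,\ell]$ with a step source $f$. Let $y\in\overline{D(E)}$ with $d:=\|y-u(0)\|<\infty$, and let $\kappa>0$. There is a solution $\tilde u$ with source $\tilde f\in L^\infty(0,\ell;H)$ such that
$$\tilde u(0)=y,\qquad\|\tilde f(t)\|\le4\kappa\ \text{ a.e.},\qquad|\{t:\tilde u(t)\ne u(t)\}|\le\frac1\kappa\Big(d+\int_0^\ell\|f\|\Big).$$

*Proof.* Continue $u$ to $[0,\infty)$ with zero source. Put
$$F(t)=d+\int_0^t\|f\|-\kappa t,\qquad G(t)=\min\Big\{0,\min_{[0,t]}F\Big\},\qquad O=\{F>G\}.$$
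The set $O$ is a finite union of bounded intervals. Off $O$ we have $\|f\|\le\kappa$ a.e., and on $O$ we have $G'=0$. The function $F-G$ starts at $d$ and is eventually zero, so
$$\kappa|O|=d+\int_O\|f\|.$$

Let $a<b$ be the endpoints of a component of $O$. Since $F(b)=G(b)$,
$$\int_s^b\|f\|\le\kappa(b-s)\qquad(a\le s\le b).\tag{13}$$
Put $y_0=y$ if $a=0$, and $y_0=u(a)$ otherwise. As $F(b)\le0$, we have $\|y_0-u(a)\|\le\kappa(b-a)$. It suffices to join $y_0$ to $u(b)$ on $[a,b]$ by a solution whose source is bounded in $H$ and has $X$-norm at most $4\kappa$. We then keep $\tilde u=u$ off $O$.

Set $t_i=b-2^{-i}(b-a)$, $\ell_i=t_{i+1}-t_i$, and
$$y_{i+1}=S_{\ell_i}u(t_i),\qquad e_i=\frac{u(t_i)-y_i}{\ell_i}\qquad(i\ge0).$$
By (4) and (13), $\|e_i\|\le4\kappa$ and $\sup_i\|e_i\|_H<\infty$. Define
$$\tilde u(t_i+s)=S_s(y_i+se_i),\qquad0\le s\le\ell_i.$$
This is well defined because $\overline{D(E)}$ is convex, and it is continuous on $[a,b)$. For $t_i\le t<t+h\le t_{i+1}$, contraction gives
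$$\|\tilde u(t+h)-S_h\tilde u(t)\|\le h\|e_i\|,$$
and the same estimate holds in $H$.

Together with (P3), this shows that $\tilde u$ is locally Lipschitz on $(t_i,t_{i+1})$ with values in $D(A)$. At its points of differentiability,
$$\tilde f(t):=\tilde u'(t)+A^0\tilde u(t)=\lim_{h\downarrow0}\frac{\tilde u(t+h)-S_h\tilde u(t)}h\quad\text{in }H.$$
Thus $\tilde f$ is measurable, bounded in $H$, and satisfies $\|\tilde f\|\le4\kappa$. By uniqueness on each $[t_i,t_{i+1}]$, the function $\tilde u$ is the solution with data $(y_0,\tilde f)$. Its value at $b$ is $\lim y_i=u(b)$. ∎

Next we show that, along a homogeneous solution, the situation of Lemma 3 occurs on most intervals of some controlled length.

**Lemma 5.** For each $\sigma\in(0,1)$ there is $M_0=M_0(q,\sigma)$ with the following property. Let $U(t)=S_ty_0$, where $Ay_0$ contains an element of $X$-norm at most $1$. Then, for some $M\le M_0$, all but at most $\sigma M$ intervals of the uniform partition of $[0,1]$ into $M$ parts are *good*. Here $I=[a,b]$ is good if there are $y$ and $\eta\in Ay$ with
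$$\|y-U(a)\|\le\sigma|I|,\qquad\Big\|\eta+\frac{U(b)-U(a)}{|I|}\Big\|\le\sigma.$$

*Proof.* Comparing $U$ with the constant solution $y_0$ in (4) gives
$$\|U(t+h)-U(t)\|\le\|S_hy_0-y_0\|\le h.$$
So $V=U'$ satisfies $\|V\|\le1$ a.e. Write $V_I$ for its mean over $I$.

*Step 1: a nearby point of the graph of $A$.* Let $I=[a,b]$ and $J=[a,a+|I|/N]$, where $N$ is a large integer. Put
$$h=\tfrac12\sigma|I|,\qquad y=R_h\big(U(a)-hV_J\big),\qquad d=\frac{U(a)-y}h,\qquad\eta=d-V_J\in Ay.$$
For a.e. $s$ we have $U(s)=R_h(U(s)-hV(s))$. Applying (3) and letting $s\downarrow a$ gives $\|y-U(a)\|\le2h=\sigma|I|$. Hence $\|d\|\le2$ and $\|\eta\|\le3$.

For $s\in J$, write $U(s)-y=h(d+e(s))$, so that $\|e(s)\|\le2/(\sigma N)$. By (5), $\langle V(s)+\eta,j(d+e(s))\rangle\le0$ for a.e. $s$. Averaging over $J$ yields
$$\|d\|^q=\langle V_J+\eta,j(d)\rangle\le4\sup_{s\in J}\|j(d+e(s))-j(d)\|_{X^*}.$$
Fix $N=N(q,\sigma)$ so large that this forces $\|\eta+V_J\|=\|d\|\le\sigma/2$. Then $I$ is good whenever $\|V_J-V_I\|\le\sigma/2$.

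*Step 2: choice of scale.* Let $V_k$ be obtained by averaging $V$ over the partition of mesh $N^{-k}$. In the space $Y=L^q(0,1;X)$,
$$\|V_k\|_Y\le\big\|\tfrac12(V_k+V_{k+1})\big\|_Y\le1.$$
The function $\|\cdot\|_Y^q$ is uniformly convex on the unit ball. So $\|V_{k+1}-V_k\|_Y>\tau$ implies $\|V_{k+1}\|_Y^q\ge\|V_k\|^q_Y+c(q,\tau)$ with $c(q,\tau)>0$. Consequently $\|V_{k+1}-V_k\|_Y\le\tau$ for some $k\le1/c(q,\tau)$.

Take $M=N^k$. By Chebyshev's inequality, at most $MN(2\tau/\sigma)^q$ intervals have $\|V_J-V_I\|>\sigma/2$. Choose $\tau$ so that $N(2\tau/\sigma)^q\le\sigma$. ∎

**Lemma 6 (measure estimate).** For each $\varepsilon\in(0,1)$ there is $\delta=\delta(q,\varepsilon)\in(0,1)$ with the following property. Let $u$ be a solution on $[a,b]$ with a step source. If $Au(a)$ contains an element of $X$-norm at most $\lambda$, and $\int_a^b\|f\|\le\delta\lambda(b-a)$, then
$$|\{t\in[a,b]:\|u'(t)\|>5\lambda\}|\le\varepsilon(b-a).$$

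*Proof.* With $\ell=b-a$, replace $u$ by $u(a+\ell t)/(\lambda\ell)$ and $E$ by $E(\lambda\ell\,\cdot)/(\lambda^2\ell)$. This preserves (CA), so we may assume $[a,b]=[0,1]$ and $\lambda=1$.

Let $\sigma\le1/36$. Apply Lemma 5 to $U(t)=S_tu(0)$, and take $\delta=\sigma/M_0$. Let $I$ be a good interval, with left endpoint $t_0$ and associated pair $(y,\eta)$. By (4),
$$\|y-u(t_0)\|+\int_I\|f\|\le\sigma|I|+\delta\le2\sigma|I|.$$
Lemma 4 with $\kappa=\sqrt\sigma$ gives a solution $\tilde u$ on $I$ with
$$\tilde u(t_0)=y,\qquad\|\tilde f\|\le4\sqrt\sigma,\qquad|\{\tilde u\ne u\}|\le2\sqrt\sigma|I|.$$

Let $\bar v$ be the mean of $\tilde u'$ over $I$. Comparing $\tilde u$ with $U$ by (4) gives $\|\bar v-V_I\|\le6\sqrt\sigma$. Hence
$$\|\bar v\|\le2,\qquad\|\tilde f-\eta-\bar v\|\le11\sqrt\sigma,\qquad\|\tilde f-\eta\|\le4.$$
By (11) and Lemma 3,
$$\int_I(\|\tilde u'\|-4)_+^q\le C(q)\sqrt\sigma\,|I|.$$
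Since $u'=\tilde u'$ a.e. on $\{u=\tilde u\}$, we get $|\{\|u'\|>5\}\cap I|\le(C(q)+2)\sqrt\sigma|I|$. The intervals that are not good have total length at most $\sigma$. It remains to choose $\sigma$ small. ∎

**Proof of Theorem C.** As before, we may assume $\eta=0$. Suppose first that $f$ is a step source. Put $N(t)=\|\xi(t)\|$, and let $F$ be the uncentered maximal function of $\|f\|\mathbf 1_{[0,T]}$. Given $\varepsilon\in(0,1)$ and $\lambda>0$, take $\delta$ from Lemma 6 and define
$$G=\{t\in[0,T]:Au(t)\text{ contains an element of }X\text{-norm}\le\lambda\},$$
$$B=\{t\in(0,T):N(t)>6\lambda,\ F(t)\le\delta\lambda\}.$$
Then $0\in G$, and $\|u'\|>5\lambda$ a.e. on $B$. We claim that
$$|B\cap(a,b)|\le\varepsilon(b-a)\qquad(a\in\overline G,\ a<b\le T).\tag{14}$$
If $B$ meets $(a,b)$, then $\int_a^b\|f\|\le\delta\lambda(b-a)$. So Lemma 6 gives (14) for $a\in G$, and the general case follows by continuity.

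By (14) and the Lebesgue density theorem, $|B\cap\overline G|=0$. The components of $(0,T)\setminus\overline G$ have left endpoints in $\overline G$, and $N>\lambda$ a.e. on them. An $A_r$ weight satisfies $\omega(Z)\le C(|Z|/|I|)^\alpha\omega(I)$ for measurable subsets $Z$ of an interval $I$, with some $\alpha>0$. Applying (14) on each component, we obtain
$$\omega\{N>6\lambda\}\le C\varepsilon^\alpha\,\omega\{N>\lambda\}+\omega\{F>\delta\lambda\}.\tag{15}$$

We finish by the usual good-$\lambda$ argument. Choose $\varepsilon$ with $C\varepsilon^\alpha\le6^{-r}/2$, and integrate (15) against $\lambda^{r-1}d\lambda$ over $(0,L)$. The first term on the right is finite and can be absorbed. Letting $L\to\infty$ and using Muckenhoupt's maximal theorem gives
$$\int N^r\omega\le C\int F^r\omega\le C\int\|f\|^r\omega.$$
For the weak type bound, take $\omega=1$ and $\varepsilon=1/12$. Multiply (15) by $6\lambda$, take the supremum over $\lambda<L$, absorb, and use the weak type bound for $F$. Since $u'=f-\xi$, both assertions follow for step sources.

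For general $f$, choose step sources $f_k\to f$ both in $L^2(0,T;H)$ and in the norm on the right side of the desired estimate. By (4) and (6), $u_k\to u$ uniformly in $H$ and $u_k'\rightharpoonup u'$ in $L^2(0,T;H)$. Moreover,
$$\int\|u_k'\|_H^2=\int\langle f_k,u_k'\rangle+E(u_0)-E(u_k(T)).$$
Lower semicontinuity of $E$ gives $\limsup\int\|u_k'\|_H^2\le\int\|u'\|_H^2$, so the convergence is strong. Along a subsequence, $\|u'(t)\|\le\liminf\|u_k'(t)\|$ for a.e. $t$. Fatou's lemma completes the proof. ∎

Theorem A follows from Theorems B and C with $u_0=\eta=0$, together with the optimality proved in Section 4.

## 6. Second derivatives in space

Theorem A reduces spatial estimates to the elliptic theory on time slices. The following corollary is the only statement in this paper that depends on the preprint [DKM].

**Corollary.** Let $n\ge2$, let $\Omega$ be bounded, and let $u$ be as in Theorem A. If $1<q<2+\sigma_0(n,p)$, $1<r<\infty$ and $B_{2R}\Subset\Omega$, then
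$$\big\|D(|Du|^{p-2}Du)\big\|_{L^r(0,T;L^q(B_R))}\le C(n,p,q,r,R,\Omega)\,\|f\|_{L^r(0,T;L^q(\Omega))}.$$

*Proof.* Theorem 1 of [DKM] applies to solutions of $-\Delta_pw=\mu$ that are limits of solutions with smooth data. For $q$ in the stated range it gives
$$\|D(|Dw|^{p-2}Dw)\|_{L^q(B_R)}\le C\big(\||Dw|^{p-1}\|_{L^1(B_{2R})}+\|\mu\|_{L^q(B_{2R})}\big).$$
For a.e. $t$, the function $w=u(t)\in W^{1,p}_0(\Omega)$ solves this equation with $\mu=\xi(t)$. Testing with truncations of $w$ gives the standard Boccardo–Gallouët bound
$$\||Dw|^{p-1}\|_{L^s(\Omega)}\le C\|\mu\|_{L^1(\Omega)}\quad\text{for some }s>1.$$

Let $w_i$ solve the Dirichlet problem with smooth data $\mu_i\to\mu$ in $L^1$. Testing with truncations of $w-w_i$ shows that $w_i\to w$ and $Dw_i\to Dw$ in measure. With the uniform integrability given by the truncation estimates, this shows that $w$ is a limit of the required kind. Now take the $L^r$ norm in time and apply part 3 of Theorem A. ∎
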